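\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\XX}{\mathcal X}
\newcommand{\RR}{\mathcal R}
\newcommand{\oa}{{\mathcal O}_A}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title[Ordered $K$-theory in real rank zero]
{The ordered $K$-theory of $C^*$-algebras\\ of real rank zero and stable rank one}
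\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the ordered $K_0$-groups of the separable, nowhere scattered
$C^*$-algebras of real rank zero and stable rank one are exactly the countable
weakly divisible Riesz groups. In particular, every countable simple Riesz
group, however perforated, is the $K_0$-group of a simple $C^*$-algebra of real
rank zero and stable rank one.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\A$ be a separable $C^*$-algebra of real rank zero and stable rank one. By
a theorem of Zhang \cite{zha}, $K_0(\A)$ is a countable Riesz group. Which Riesz
groups arise in this way? This is the cancellative case of the realization
problem for real rank zero $C^*$-algebras; see \cite{abcpv} for a recent account
of that problem.

For the Cuntz-Krieger algebra $\oa$ of an infinite matrix, Exel and Laca
\cite{el} read $K_0$ off the defining relations, as the cokernel of $I-A^t$.
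Formulas of this kind can be run backwards to build algebras with prescribed
$K$-theory. The purely infinite simple algebras $\oa$ realize all countable
abelian groups \cite{szy}. The approximately finite ones realize all countable
dimension groups \cite{kst}, which by the Effros-Handelman-Shen theorem
\cite{ehs} are the countable \emph{unperforated} Riesz groups. The range
theorems of Elliott \cite{ell} and of Elliott and Gong \cite{eg} admit torsion,
but still assume weak unperforation. Perforated $K_0$-groups of simple algebras
were constructed in \cite{vil,ev}, outside the class of real rank zero.

Here we dispense with unperforation altogether. Theorem \ref{main} says that a
countable ordered group is the $K_0$-group of a separable, nowhere scattered
$C^*$-algebra of real rank zero and stable rank one if and only if it is a Riesz
group in which every positive element has the form $2a+3b$ with $a,b\geq0$. The
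last condition reflects the absence of elementary subquotients, and it holds in
every simple Riesz group other than $\Z$. The ideal lattice is arbitrary.

The algebra is built from generators and relations. We adjoin partial isometries
to identify projections, as Bergman \cite{ber} did for rings and Ara and
Goodearl \cite{ag} for $C^*$-algebras, and we adjoin approximate spectral
projections to reach real rank zero. Section \ref{univ} describes the effect of
these two operations on ordered $K$-theory. The main difficulty is that each new
spectral projection must be given a class in the \emph{prescribed} group, and
this class is subject to infinitely many inequalities. In Section \ref{range} we
use finite-dimensional representations, in the manner of the point evaluations
of \cite{goo2}, to reduce these to finitely many. Finite systems are solved in
Section \ref{ineq} by a form of Euclid's algorithm.

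\section{Preliminaries.}\label{prelim}

We write $\N=\{0,1,2,\dots\}$. Ordered groups are abelian, partially ordered and
directed. A \emph{Riesz group} is an ordered group $G$ with the interpolation
property, or equivalently one whose positive cone has refinement. An
\emph{ideal} is a convex directed subgroup. The ideal generated by $g\in G^+$ is
denoted by $\gen g$ and called \emph{principal}. For $g\in (G/I)^+$ we write
$I+\gen g$ for the ideal generated by $I$ and a positive lift of $g$.

Ideals and quotients of a Riesz group are Riesz groups, and the ideals form a
distributive lattice under sum and intersection \cite[Chapter 2]{goo}. Hence the
Chinese remainder theorem holds: finitely many classes $g_i\in G/I_i$ which
agree modulo each $I_i+I_j$ come from a unique class modulo $\bigcap I_i$. That
class is positive if the $g_i$ are. Indeed, if $-g\leq a$ and $-g\le b$ with
$a\in I^+$ and $b\in J^+$, an element between $\{-g,0\}$ and $\{a,b\}$ lies in
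$I\cap J$.

We call $G$ \emph{weakly divisible} if each $g\in G^+$ equals $2a+3b$ for some
$a,b\in G^+$. Then $2(a+b)\leq g\leq 3(a+b)$. By iteration, for every $n$ there
is $g'\geq0$ with $ng'\leq g$ and $\gen{g'}=\gen g$.

\begin{lemma}\label{riesz}
Let $G$ be a Riesz group.
\begin{enumerate}
\item[(i)] Let $X_1,\dots,X_r$ be finite nonempty subsets of $G$ such that
$x_1+\dots+x_r\geq c$ whenever $x_i\in X_i$. Then there are lower bounds $y_i$
of $X_i$ with $y_1+\dots+y_r\geq c$.
\item[(ii)] If $I$ is an ideal, $u,g\in G^+$ and $u\in I+\gen g$, then there is
$u'$ such that $0\leq u'\leq u$, $\gen{u'}=\gen u$, and $u'\leq g$ modulo $I$.
\item[(iii)] If $u$ is an order unit, $g\in G^+$ and $d\geq1$, then $g=da+r$
with $a\geq 0$ and $0\leq r\leq du$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), interpolate $y_1$ between $c-(X_2+\dots+X_r)$ and $X_1$, replace $X_1$
by $\{y_1\}$, and continue. For (ii), write $u=u_0+u_1+\dots+u_n$ with
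$u_0\in I^+$ and $0\le u_k\leq g$ for $k\geq1$. Interpolate $w$ between
$\{u_1,\dots,u_n\}$ and $\{g,u-u_0\}$, and put $u'=u_0+w$. For (iii), write
$g=g_1+\dots+g_n$ with $0\leq g_k\leq u$. A common refinement of the
decompositions $u=g_k+(u-g_k)$ gives $u=\sum u_i$ and $g=\sum n_iu_i$ with
$u_i\geq0$ and $n_i\in\N$. Now divide each $n_i$ by $d$ with remainder.
\end{proof}

The lower bounds of a finite set are directed upwards, by interpolation. So in
(i) equal sets may be given equal lower bounds, and finitely many conditions of
the same kind may be met at once.

We shall use the following standard consequences of the lemmas of Gordan and
Dickson, cf.\ \cite[Chapter 2]{bg}. Let $M$ be a finitely generated submonoid of
a finitely generated abelian group $L$. An \emph{$M$-module} is a subset
$X\subset L$ with $X+M\subset X$, and a \emph{state} of $M$ is a homomorphism
$M\to\N$, which we extend to $M-M$.
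\begin{enumerate}
\item[(F1)] The inverse image of $M$ under a homomorphism from a finitely
generated abelian group into $L$ is finitely generated.
\item[(F2)] Submodules of finitely generated $M$-modules are finitely generated.
The \emph{saturation} of $M$, which is the set of $x\in M-M$ having a positive
multiple in $M$, is a finitely generated $M$-module.
\item[(F3)] The states span a rational polyhedral cone, and the saturation is
the set where all states are nonnegative. If $M$ lies in the positive cone of an
ordered group, some state is strictly positive on $M\setminus\{0\}$.
\item[(F4)] If $M$ is graded by $\Z$, its part of any given degree is a finitely
generated module over its part of degree zero.
\end{enumerate}

For a $C^*$-algebra $\A$ we denote by $V(\A)$ the monoid of Murray-von Neumann
classes of projections over $\A$, that is, in matrix algebras over $\A$. Suppose
$\A$ has real rank zero \cite{bp}. Then $K_0(\A)$ is the Grothendieck group of
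$V(\A)$, the monoid $V(\A)$ has refinement, and its order ideals correspond to
the ideals of $\A$ \cite{zha}. The algebra has stable rank one if and only if
$V(\A)$ is cancellative \cite{bh}. It is \emph{nowhere scattered}, meaning that
no nonzero ideal of a quotient is elementary, if and only if every element of
$V(\A)$ has the form $2a+3b$ \cite{pr,tv}.

\section{$K$-theory for two universal constructions.}\label{univ}

In this section $B$ is a separable unital $C^*$-algebra, and universal algebras
generated by $B$ share its unit. Given orthogonal projections $e,f\in B$, let
$B[e,f]$ be the universal $C^*$-algebra generated by $B$ and an element $v$ with
$$v^*v=e,\qquad vv^*=f.$$
Given a self-adjoint $y=y_+-y_-\in B$, let $B[y]$ be the universal $C^*$-algebra
generated by $B$ and a projection $p$ with
$$py_+=y_+,\qquad py_-=0.$$
Every representation of $B$ extends to $B[y]$, with $p=\chi_{(0,\infty)}(y)$, so
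$B\subset B[y]$.

The next proof combines the familiar linearization of noncommutative polynomials
with a separation argument. The latter is known in control theory as the
$S$-procedure; compare \cite{bgm}.

\begin{proposition}\label{kzero}
\begin{enumerate}
\item[(i)] If $e$, $f$ and $1-e-f$ are nonzero, then
$K_0(B[e,f])=K_0(B)/\Z([e]-[f])$, and the positive cone is the image of
$K_0(B)^+$.
\item[(ii)] The group $K_0(B[y])$ is generated by $[p]$ and the image of
$K_0(B)$. An element of $K_0(B)$ whose image is positive is itself positive.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $C$ be the algebra in question. Let $E,F$ be projections over $B$, and let
$T=FTE$ be a matrix over the dense $*$-subalgebra generated by $B$ and $v$,
respectively $p$. We regard $T$ as a map $E\to F$ and suppose that it is left
invertible. Expand $T$ into monomials and give each occurrence of a new
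generator its own index. This yields
$$T=d+cW(1-aW)^{-1}b,$$
where $a,b,c,d$ are matrices over $B$, the matrix $a$ is strictly lower
triangular, and $W$ is a diagonal $k\times k$ matrix with diagonal entries in
$\{v,v^*\}$, respectively equal to $p$. Put $R=W^*W$ and $R'=WW^*$ in case (i),
and $R=R'=1_k$ in case (ii). After compressing the coefficients by these
projections we get a map over $B$,
$$\Phi:E\oplus R\oplus R'\to F\oplus R,\qquad
\Phi(\xi,\alpha,\beta)=(d\xi+c\beta,\ \alpha-b\xi-a\beta).$$
In any representation of $C$, this map is injective on the vectors with
$\beta=W\alpha$. Indeed, such a vector in the kernel has
$\alpha=(1-aW)^{-1}b\xi$ and $T\xi=0$.

We now replace $(\alpha,\beta)$ by new coordinates $(\eta,\eta')$ and define a
real vector space of self-adjoint matrices $\Omega$ over $B$. In case (i) we
permute the summands of $R\oplus R'$ to obtain $e^{\oplus k}\oplus f^{\oplus k}$.
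The condition $\beta=W\alpha$ becomes $\eta'_i=v\eta_i$, and we take
$$\Omega=(\Lambda\otimes e)\oplus(-\Lambda\otimes f),\qquad
\Lambda=\Lambda^*\in M_k(\C).$$
In case (ii) we put $\eta=\beta$ and $\eta'=\alpha-\beta$. The condition becomes
$p\eta_i=\eta_i$ and $p\eta_i'=0$, and we take
$$\Omega=\begin{pmatrix}t\,y_-&\Lambda\\ \Lambda^*&t\,y_+\end{pmatrix},\qquad
t\in\mathbb R,\quad \Lambda\in M_k(\C).$$
We claim that for some $\Omega$,
\begin{equation}\label{lmi}
\Phi^*\Phi+(0\oplus\Omega)\quad\text{is positive and invertible.}
\end{equation}

If not, the Hahn-Banach theorem gives a state which vanishes on $\Phi^*\Phi$ and
on every $0\oplus\Omega$. Thus there are a representation of $B$ on a separable
Hilbert space $H$ and a unit vector $(\xi,\eta,\eta')\in\ker\Phi$ such that the
quadratic form of every $\Omega$ vanishes at $(\eta,\eta')$.

In case (i) this says that $(\eta_i)$ and $(\eta'_i)$ have the same Gram matrix.
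Add a separable representation so that $eH$ and $fH$ are infinite dimensional.
Then $\eta_i\mapsto\eta'_i$ extends to a unitary $v:eH\to fH$. In case (ii) it
says that $y_-\eta_i=0$, $y_+\eta'_i=0$ and $\eta_i\perp\eta'_j$ for all $i,j$.
The projection $p$ onto the closed span of $y_+H$ and the $\eta_i$ then
satisfies the defining relations and kills the $\eta'_j$. In both cases we have
a representation of $C$ in which $\beta=W\alpha$. This contradiction proves the
claim.

Condition \eqref{lmi} is open, so we may take $\Lambda$ invertible. Then
$\Omega$ is invertible; in case (ii) this is because one of its diagonal blocks
vanishes at each point of the spectrum of $y$. Let $n$ be the negative spectral
projection of $\Omega$. By \eqref{lmi}, $\Phi$ is left invertible on
$E\oplus n$, whence
$$[E]+[n]\leq[F]+[R]\quad\text{in }K_0(B).$$
In case (i), $[n]\equiv k[e]\equiv[R]$ modulo $[e]-[f]$. In case (ii), deforming
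$t$ to $0$ deforms $n$ to the projection onto the graph of a scalar unitary, so
$[n]=k[1]=[R]$. Now suppose that $x\in K_0(B)$ has positive image. We may write
$x=[F]-[E]$ with $E$ subequivalent to $F$ over $C$, and then a $T$ as above
exists by density. So $x$ is positive modulo $[e]-[f]$ in case (i), and positive
in case (ii).

It remains to describe the groups. In case (i), $C$ is the full amalgamated free
product $B*_{\C^3}(M_2\oplus\C)$. Thomsen's six-term sequence for separable
algebras amalgamated over a finite-dimensional subalgebra
\cite[Theorem 2.7]{tho} gives the exact sequence
$$K_0(\C^3)\to K_0(B)\oplus K_0(M_2\oplus\C)\to K_0(C)\to0,$$
which is the assertion.

In case (ii), let $r$ be a projection over $C$. Choose a matrix $r_0$ over the
dense subalgebra with $\|r-r_0\|<1/2$. The loop $T(\zeta)=1+(\zeta-1)r_0$
represents the Bott image of $[r]$ in $K_1(C(\T,C))$. Linearizing $r_0$ gives a
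loop $\Phi(\zeta)$. Since \eqref{lmi} is open and convex in $(t,\Lambda)$, a
partition of unity provides continuous $t(\zeta)$ and $\Lambda(\zeta)$
satisfying it. We may take $\Lambda$ invertible, because $C(\T,M_k)$ has stable
rank one. Deforming $t$ to $0$ as before, we find $w$ over $C(\T,C^*(1,y))$ with
$w^*w=1_k$ and $ww^*=n$.

Let $\iota:1_k\to1_{2k}$ be the isometry $\alpha\mapsto(p\alpha,(1-p)\alpha)$.
Then
$$\Phi\circ(1\oplus\iota)=\begin{pmatrix}d&cW\\-b&1-aW\end{pmatrix}$$
is invertible and has the same $K_1$-class as $T$. Since
$\iota^*\Omega\iota=0$, the maps $\iota_\tau=(n+\tau(1-n))\iota$, for
$0\leq\tau\leq1$, are bounded below and satisfy
$\iota_\tau^*\Omega\iota_\tau\leq0$. By \eqref{lmi} the maps
$\Phi\circ(1\oplus\iota_\tau)$ are all left invertible, so by connectedness they
are all invertible. At $\tau=0$ we obtain the product of $\Phi\circ(1\oplus w)$
and $1\oplus w^*\iota$. The first factor is left invertible, so both are
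invertible. The first lies over $C(\T,B)$ and the second over $C(\T,D)$, where
$D=C^*(1,y,p)$. By naturality of the splitting
$K_1(C(\T,\,\cdot\,))=K_1\oplus K_0$, the class $[r]$ comes from
$K_0(B)\oplus K_0(D)$.

Finally, $D$ is generated by the self-adjoint element $y+2p-1$. So an element of
$K_0(D)$ is a function $g_1(y)p+g_2(y)(1-p)$, where $g_1$ and $g_2$ are
continuous and integer valued on compact subsets of $[0,\infty)$ and
$(-\infty,0]$ respectively. After subtracting multiples of $p$ and $1-p$, each
$g_i$ vanishes at $0$ if it is defined there. The two functions then combine to
an integer valued continuous function of $y$, which comes from $K_0(B)$.
\end{proof}

We shall use a softened form of $B[y]$. For self-adjoint $h\in B$ and
$\delta>0$, let $\tilde B$ be the universal $C^*$-algebra generated by $B$ and a
self-adjoint $y$ with $\|y-h\|\leq\delta$, and put
$$B\{h,\delta\}=\tilde B[y].$$
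In this algebra $y+\delta(2p-1)$ is self-adjoint, invertible and within
$2\delta$ of $h$. Moving $y$ linearly to $h$ deforms $\tilde B$ onto $B$, so
\emph{Proposition \ref{kzero}(ii) also holds for $B\to B\{h,\delta\}$}. If the
spectrum of $h$ misses $[-\delta,\delta]$, then $y$ is invertible and
$B\{h,\delta\}=\tilde B$. In that case the ordered $K_0$-group is that of $B$,
and $[p]=[\chi_{(0,\infty)}(h)]$.

The following is a variant of the approximation theorem of Exel and Loring
\cite{elo}.

\begin{proposition}\label{rfd}
Let $\RR$ be a class of unital finite-dimensional representations which
separates $B$ and is closed under finite direct sums.
\begin{enumerate}
\item[(i)] If $\rank\pi(e)=\rank\pi(f)$ for all $\pi\in\RR$, then the extensions
of members of $\RR$ separate $B[e,f]$.
\item[(ii)] For all but countably many $\delta$, the extensions of members of
$\RR$ separate $B\{h,\delta\}$.
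\end{enumerate}
\end{proposition}

\begin{proof}
Let $H$ be a separable unital representation of $B$. The vector states of
members of $\RR$ form a convex, weak$^*$ dense subset of the state space.
Decomposing $H$ into cyclic representations, we can therefore embed it in the
ultraproduct of a sequence $(\pi_n,H_n)$ from $\RR$. By the Gram-Schmidt
process, an orthonormal sequence in $H$ lifts to vectors in the $H_n$ in such a
way that each finite initial segment is orthonormal for almost all $n$.

(i) Let $H$ be a representation of $B[e,f]$. Lift an orthonormal basis $(\xi_i)$
of $eH$ to the spaces $\pi_n(e)H_n$, and lift $(v\xi_i)$ to $\pi_n(f)H_n$. As
the ranks agree, there are unitaries $v_n$ between these spaces that match
longer and longer initial segments. Their ultraproduct and its adjoint restrict
to $v$ and $v^*$ on $H$. So $H$ is contained in an ultraproduct of extensions.

(ii) Let $H$ be a representation of $B\{h,\delta'\}$ with $\delta'<\delta$, and
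let $y'=y+\gamma(2p-1)$ with $0<\gamma\leq\delta-\delta'$. Compressing $y'-h$ to
initial segments of a basis, we get self-adjoint operators $y_n$ on $H_n$ with
$\|y_n-\pi_n(h)\|\leq\delta$ whose ultraproduct restricts to $y'$. As $y'$ is
invertible, the ultraproduct of the projections $p_n=\chi_{(0,\infty)}(y_n)$
restricts to $p$. Let $\gamma\to0$. We see that for each polynomial in $B$, $y$
and $p$, the supremum of its norms in the extensions to $B\{h,\delta\}$ is at
least its norm in $B\{h,\delta'\}$. The latter norm is a nondecreasing function
of $\delta'$. It therefore suffices that $\delta$ be a point of continuity for
each polynomial in a countable dense family.
\end{proof}

\section{Linear inequalities in Riesz groups.}\label{ineq}

A \emph{system} over an ordered group $G$ is a finite family of pairs
$(a_i,j_i)\in G\times\Z$. We call $j_i$ the \emph{degree} of the pair. A
\emph{solution} is an $m\in G$ with $a_i+j_im\geq0$ for all $i$. The system is
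\emph{consistent} if
$$\textstyle\sum n_ia_i\geq0\quad\text{whenever } n_i\in\N \text{ and }
\sum n_ij_i=0.$$
By (F1) this amounts to finitely many conditions. Since $G$ may be perforated,
we cannot solve a consistent system by clearing denominators.

\begin{proposition}\label{divisible}
Let $H$ be a Riesz group with $dH^+=H^+$ for all $d\geq1$. Then every consistent
system over $H$ has a solution.
\end{proposition}

\begin{proof}
We show by induction on $d\geq1$ that a pair $(a,\pm d)$ in a consistent system
can be replaced by a pair $(b,\pm1)$ with $db=a$, without destroying
consistency. This suffices. Indeed, $b\pm m\geq0$ implies $a\pm dm\geq0$, and a
consistent system with degrees in $\{0,\pm1\}$ is solved by interpolation.

The case $d=1$ is trivial, and by symmetry we may consider $(a,d)$. Among the
$\N$-linear combinations of the other pairs, those of degree at most zero are
generated by finitely many, say $(c_t,-n_t)$. We need $b$ with $db=a$ and
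$c_t+n_tb\geq0$ for all $t$. Write $n_t=k_td+i_t$ with $0\leq i_t<d$. Our task is
then to solve the auxiliary system
$$(a,-d),\qquad(-a,d),\qquad(c_t+k_ta,\ i_t).$$
This system is consistent. A combination of degree zero in which the last pairs
have coefficients $l_t$ has first coordinate
$\sum l_tc_t+(\sum l_tn_t/d)\,a$, and this comes from a combination of degree
zero in the original system.

Discard the pairs with $i_t=0$, which hold automatically. By the induction
hypothesis, replace the other pairs $(c_t+k_ta,i_t)$ one at a time by pairs
$(b_t,1)$. Consistency now gives $a+b_{t_1}+\dots+b_{t_d}\geq0$ for all choices
of indices. By Lemma \ref{riesz}(i), the $b_t$ have a lower bound $b'$ with
$a+db'\geq0$. (If there are no $b_t$, use directedness.) Write $a+db'=dw$ with
$w\geq0$. Then $b=w-b'$ satisfies $db=a$ and $b_t+b\geq w\geq0$.
\end{proof}

\begin{proposition}\label{solve}
Let $G$ be a weakly divisible Riesz group and $z\in G^+$. Suppose that the
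system $(a_i,j_i)$ is consistent and that $m_0\in G$ solves it modulo $\gen z$.
Then there is $m\in m_0+\gen z$ such that $a_i+j_im+z\geq0$ for all $i$.
\end{proposition}

\begin{proof}
After a translation, $m_0=0$. Then $a_i\geq-kz$ for some $k$ and all $i$. For
large $l$, the finitely many consistency conditions remain true when any of
their summands $a_i$ are replaced by $lz$. By Lemma \ref{riesz}(i) and the
remark after it, there are lower bounds $a_i'\geq-kz$ of $\{a_i,lz\}$ such that
the system $(a_i',j_i)$ is consistent. These elements lie in $\gen z$, so we may
assume that $G=\gen z$.

Consider all functions $g$ from the set of order units of $G$ to $G$. Declare
$g\geq0$ if there is $n\in\N$ with $g(u)+nu\geq0$ for all $u$, and factor out
the functions that are both positive and negative. The resulting ordered group
$H$ is a Riesz group, by pointwise interpolation. It satisfies $dH^+=H^+$ by
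Lemma \ref{riesz}(iii). Apply Proposition \ref{divisible} to the constant
functions $a_i$. We obtain a function $m$ and a number $n$ with
$a_i+j_im(u)+nu\geq0$ for all $i$ and $u$. By weak divisibility, there is an
order unit $u$ with $nu\leq z$.
\end{proof}

\section{Finite models and the range of $K_0$.}\label{range}

Let $B$ be a separable unital $C^*$-algebra, possibly zero. Let $M$ be a
finitely generated submonoid of an abelian group, and let
$\varphi:K_0(B)\to M-M$ be a homomorphism carrying $K_0(B)^+$ into $M$. A
homomorphism $s:M-M\to\Z$ is a \emph{type} of the unital finite-dimensional
representation $\pi$ if $\rank\pi(e)=s(\varphi[e])$ for all projections $e$ over
$B$. The zero representation is allowed. We call $(B,\varphi,M)$ \emph{rich} if
\begin{enumerate}
\item[(R1)] the representations having a type separate $B$, and
\item[(R2)] every state of $M$ has a positive multiple which is a type.
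\end{enumerate}

\begin{lemma}\label{push}
Let $(B,\varphi,M)$ be rich. Let $\psi$ be a homomorphism from $M-M$ to an
ordered group, taking nonzero elements of $M$ to nonzero positive elements. Then
$(B,\psi\varphi,\psi(M))$ is rich.
\end{lemma}

\begin{proof}
Condition (R2) is clear. Let $s_0$ be a state of $\psi(M)$ which is strictly
positive away from $0$, and let $\pi$ have type $s$ for the original triple. For
large $n$, $ns_0\psi-s$ is a state of $M$. So some $\pi'$ has type
$l(ns_0\psi-s)$ with $l\geq1$. Then $\pi^{\oplus l}\oplus\pi'$ contains $\pi$
and has type $lns_0$ for the new triple. This gives (R1).
\end{proof}

\begin{definition}\label{model}
A \emph{model} over a Riesz group $G$ consists of
\begin{itemize}
\item a finite set $\LL$ of principal ideals of $G$, containing $0$ and closed
under sums;
\item a separable unital $C^*$-algebra $B=B_0$ with quotients $B_I$, $I\in\LL$;
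\item homomorphisms $\varphi_I:K_0(B_I)\to G/I$ and finitely generated monoids
$M_I\subset(G/I)^+$.
\end{itemize}
We write $\varphi=\varphi_0$ and $G_I=M_I-M_I$, and we require the following.
\begin{enumerate}
\item[(M1)] If $I\subset J$, then $B\to B_J$ factors through $B_I$, the maps
$\varphi_I$ and $\varphi_J$ commute with the quotient maps, and $M_I$ maps into
$M_J$.
\item[(M2)] Each $(B_I,\varphi_I,M_I)$ is rich.
\item[(M3)] If $g\in M_I$, then $I+\gen g\in\LL$.
\end{enumerate}
The model is \emph{local} if there are a set $\PP\subset\LL$ and ideals
$U_P\in\LL$, for $P\in\PP$, such that for all $I\in\LL$ and $P\in\PP$,
$$U_P\subset I\iff I\not\subset P,\qquad\text{and}\qquad
B_I\to\textstyle\bigoplus_{I\subset Q\in\PP}B_Q\ \text{ is injective}.$$
A \emph{successor} of a model is a second model $(B',\varphi',\dots)$ together
with a $*$-homomorphism $\sigma:B\to B'$ such that $\varphi'\sigma_*=\varphi$.
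It is \emph{unital} if $\sigma$ is.
\end{definition}

It is enough to check (M3) on generators of $M_I$.

\begin{lemma}\label{easy}
Let a model over $G$ be given.
\begin{enumerate}
\item[(i)] For $g\in G^+$ there is a successor with
$g\in\varphi'(K_0(B')^+)$.
\item[(ii)] If $e,f$ are projections over $B$ with $\varphi[e]=\varphi[f]$, there
is a successor in which their images are equivalent.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\LL'=\LL\cup\{I+\gen g:I\in\LL\}$. For $J\in\LL'$, let $I$ be the
largest member of $\LL$ contained in $J$. By (M3), no nonzero element of $M_I$
vanishes in $G/J$. If $g\in J$, put $B'_J=B_I$ and map $M_I$ to $G/J$.
Otherwise put $B'_J=B_I\oplus\C$ and map $M_I\oplus\N$ to $G/J$ by
$(x,n)\mapsto x+ng$. By Lemma \ref{push} the images define a model.

(ii) Replacing all the $B_I$ by matrix algebras, we may assume that $e,f\in B$
are orthogonal and that $1-e-f$ is full. Put $B'_I=B_I[e,f]$ and keep $\LL$ and
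the $M_I$. The projections $e$ and $f$ have equal rank in every representation
of $B_I$ having a type. So either both vanish in $B_I$, and then $B'_I=B_I$, or
Proposition \ref{kzero}(i) applies. In either case $\varphi_I$ induces a map
$\varphi_I'$ carrying $K_0(B_I')^+$ into $M_I$. Representations having a type
extend to $B_I'$ with the same type, and these extensions separate $B'_I$ by
Proposition \ref{rfd}(i).
\end{proof}

\begin{theorem}\label{main}
For a countable ordered group $G$ the following are equivalent.
\begin{enumerate}
\item[(i)] $G$ is a weakly divisible Riesz group.
\item[(ii)] $G$ is order isomorphic to $K_0(\A)$ for a separable, nowhere
scattered $C^*$-algebra $\A$ of real rank zero and stable rank one.
\end{enumerate}
If these hold and $u$ is an order unit of $G$, one may take $\A$ unital with
$[1]$ corresponding to $u$.
\end{theorem}

\begin{proof}
That (ii) implies (i) follows from the facts at the end of Section \ref{prelim}.
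Assume (i). Starting from the model with $\LL=\{0\}$ and $B=0$, we construct a
sequence of models, each a successor of the one before. Denote their algebras by
$B^{(n)}$ and their maps to $G$ by $\varphi^{(n)}$. By a diagonal enumeration we
arrange that each of the following countably many tasks is carried out at some
stage.
\begin{enumerate}
\item[(a)] Given $g\in G^+$, make $g$ the value of $\varphi^{(m)}$ on a
projection.
\item[(b)] Given two elements of $V(B^{(n)})$ with the same image in $G$, make
them equal in $V(B^{(m)})$ for some $m>n$.
\item[(c)] Given $h$ in a fixed countable dense set of self-adjoint elements of
$B^{(n)}$, and rationals $\lambda\neq0$ and $\varepsilon>0$, make
$\lambda1_{B^{(m)}}+h$ lie within $\varepsilon$ of an invertible self-adjoint
element of $B^{(m)}$, for some $m>n$.
\end{enumerate}
Tasks (a) and (b) are possible by Lemma \ref{easy}, and task (c) by the two
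lemmas below.

Let $\A$ be the inductive limit. By (a), (b) and continuity of $V$, the maps
$\varphi^{(n)}$ induce an isomorphism $V(\A)\cong G^+$. In the unitization of
$\A$ we have
$\lambda+h=\lambda(1-1_{B^{(m)}})+(\lambda1_{B^{(m)}}+h)$. So (c) shows that the
invertible self-adjoint elements are dense among the self-adjoint elements, and
$\A$ has real rank zero. Since $V(\A)\cong G^+$, the algebra has stable rank
one, is nowhere scattered, and satisfies $K_0(\A)\cong G$. A projection over
$\A$ whose class is an order unit is full, and its corner gives the last
assertion.
\end{proof}

The first of the two lemmas would be routine if intersections of principal
ideals were always principal. They are not, even in dimension groups.

\begin{lemma}\label{localize}
Every model over a Riesz group has a unital successor which is local.
\end{lemma}

\begin{proof}
By (M3) we may replace $G$ by the largest member of $\LL$. The intersections of
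members of $\LL$ form a finite distributive lattice $\DD$ of ideals. Let $\PP$
be the set of its meet-irreducible elements other than $G$; thus
$\PP\subset\LL$. For $P\in\PP$ there is a least $U_P\in\DD$ not contained in
$P$, and
$$J=\bigcap_{P\supset J}P=\sum_{U_P\subset J}U_P\qquad(J\in\DD).$$

Let $B'_J$ be the image of $B$ in $\bigoplus_{P\supset J}B_P$. Let $N_J$ be the
set of elements of $G/J$ whose image in $G/P$ lies in $M_P$ for all $P\supset J$
in $\PP$. Then $N_J\subset(G/J)^+$. It is finitely generated by (F1), being the
intersection of $\bigoplus M_P$ with a subgroup of $\bigoplus G_P$. For
$x\in K_0(B'_J)$, the classes $\varphi_P(x)$ and $\varphi_Q(x)$ agree modulo
$P+Q\in\LL$, by (M1). So they define an element $\varphi'_J(x)\in G/J$.

The triple $(B'_J,\varphi'_J,N_J)$ is rich. Representations of the $B_P$ give
(R1). By Farkas' lemma, every state of $N_J$ has a multiple which is a sum of
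states pulled back from the $M_P$, and this gives (R2). Moreover, for $g\in N_J$
we have
$J+\gen g=\bigcap_{P\supset J}(P+\gen g)\in\DD$. We therefore have a local
successor, except that the members of $\DD$ need not be principal.

To repair this, choose principal ideals $V_P\subset U_P$ with
$V_P\not\subset P$, and put
$$J^\circ=\sum_{U_P\subset J}V_P.$$
The map $J\mapsto J^\circ$ preserves sums and $0$. It is an order embedding:
if $J\not\subset J'$, then some $P$ contains $J'$ but not $J$, and so
$V_P\subset J^\circ$ while $V_P\not\subset J'$. As the $V_P$ grow, the ordered
groups $G/J^\circ$ have direct limit $G/J$. All our groups and monoids are
finitely generated. So for large $V_P$ the inclusions $N_J-N_J\to G/J$ lift to
homomorphisms $\lambda_J$ into $G/J^\circ$ which are positive on $N_J$ and
commute with the quotient maps. These lifts are injective, and they persist when
the $V_P$ are enlarged.

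It remains to arrange (M3). For each of finitely many generators $g$ of each
$N_J$, let $\hat g\in G^+$ represent $\lambda_J(g)$, and put
$J_g=J+\gen{\hat g}\in\DD$. We want $J^\circ+\gen{\hat g}=J_g^\circ$. First
enlarge the $V_P$ so that $\hat g\in J_g^\circ$ in every case. We still need
$V_P\subset J^\circ+\gen{\hat g}$ whenever $U_P\subset J_g$ and
$U_P\not\subset J$. In that situation $U_P\subset(U_P\cap J)+\gen{\hat g}$, and
$U_P\cap J$ is a sum of ideals $U_Q\subset J$ with $U_Q\subsetneq U_P$. As $V_P$
is principal, the required inclusion is achieved by enlarging the corresponding
$V_Q$. We treat the $P$ in an order in which larger $U_P$ come first, so that
no step spoils an earlier one.

Now assign to $J^\circ$ the algebra $B'_J$, the map $\lambda_J\varphi'_J$ and
the monoid $\lambda_J(N_J)$. This is a local successor.
\end{proof}

\begin{lemma}\label{cut}
Let a local model over a weakly divisible Riesz group be given, let $h\in B$ be
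self-adjoint, and let $\varepsilon>0$. There is a unital successor in which
$\sigma(h)$ lies within $\varepsilon$ of an invertible self-adjoint element.
\end{lemma}

\begin{proof}
\emph{Step 1: the algebras.}
For $P\in\PP$, consider the distance from $0$ to the spectrum of $h$ in $B_P$.
Choose $\delta_0\in(0,\varepsilon/2)$ different from all these distances, and
let $\XX$ be the set of $P$ for which the distance is less than $\delta_0$. Put
$$Z=\sum_{P\in\XX}U_P\in\LL,\qquad \XX_I=\{P\in\XX:I\subset P\}.$$
Then $\XX_I$ is empty exactly when $Z\subset I$. In that case, by locality, the
spectrum of $h$ in $B_I$ misses $[-\delta_0,\delta_0]$. Let $m_0\in G$ be a lift
of $\varphi_Z[\chi_{(0,\infty)}(h)]\in M_Z$.

By (R1), for $P\in\XX$ there is a representation $(\pi_P,H_P)$ of $B_P$, of some
type $s_P$, in which $h$ has an eigenvalue in $(-\delta_0,\delta_0)$. Taking a
multiple, we make its multiplicity at least $6$. Put
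$$D_I=B_I\oplus\bigoplus_{P\in\XX_I}\operatorname{End}(H_P),\qquad
\sigma(b)=\bigl(b,(\pi_P(b))_P\bigr),\qquad B'_I=D_I\{\sigma(h),\delta\}.$$
Here $\delta<\delta_0$ is so close to $\delta_0$ that the chosen eigenvalues lie
in $(-\delta,\delta)$. We also choose it so that the conclusion of Proposition
\ref{rfd}(ii) holds for each $D_I$, with respect to the finite-dimensional
representations whose $B_I$-summand has a type. In $B'=B_0'$ the element
$\sigma(h)$ is approximated as required. We must turn the $B_I'$ into a model.

Killing the matrix summands gives a homomorphism $B'_I\to B_I\{h,\delta\}$. Also,
for $P\in\XX$, we can move the chosen eigenvalue to $0$ and then choose $p$
freely on its eigenspace. So there is an integer $r_P$ such that, whenever
$P\in\XX_I$, the representation of $D_I$ on $H_P$ has two extensions $\pi_P^\pm$
to $B'_I$ with $\rank\pi_P^\pm(p)=r_P\pm3$.

\smallskip
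\emph{Step 2: classes for the matrix summands.}
We choose $q_P\in G^+$ with $\gen{q_P}=U_P$, for $P\in\XX$, such that
\begin{equation}\label{small}
2\sum_{P\in\XX_I}|s_P(x)|\,q_P\leq x\quad\text{in }G/I
\end{equation}
for every $I$ and each of finitely many generators $x$ of $M_I$. To do so, take
$x'\geq0$ in $G/I$ with $\gen{x'}=\gen x$ and $2\sum_P|s_P(x)|\,x'\leq x$. If
$s_P(x)\neq0$, then $I+\gen x\not\subset P$. By (M3) and locality,
$U_P\subset I+\gen{x'}$. Repeated use of Lemma \ref{riesz}(ii) now gives a
generator $q_P$ of $U_P$ with $q_P\leq x'$ modulo $I$ in all these cases.

Put $z=\sum_{P\in\XX}q_P$, so that $\gen z=Z$, and define $\theta_I:G_I\to G/I$ by
$$\theta_I(x)=x-\sum_{P\in\XX_I}s_P(x)\,q_P.$$
Since $q_P\in I$ for $P\notin\XX_I$, these maps commute with the quotient maps.
By \eqref{small},
\begin{equation}\label{theta}
0\leq\theta_I(x)\leq2x\quad\text{and}\quad x\leq2\theta_I(x)\qquad(x\in M_I).
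\end{equation}

\smallskip
\emph{Step 3: the inequalities.}
We grade $G_I\oplus\Z$ by its second coordinate, and consider the submonoid
$$N_I=(M_I\oplus0)+\bigl\{(\varphi_I(a),j):a\in K_0(B_I),\
a+j[p]\geq0\text{ in }K_0(B_I\{h,\delta\})\bigr\}.$$
By Proposition \ref{kzero}(ii), its part of degree zero is $M_I$. We do not know
that $N_I$ is finitely generated, so we enclose it in a monoid that is.

By (R2), we can choose for each $J\in\LL$ finitely many representations of $B_J$
whose types are states spanning the cone of states of $M_J$. Extend them to
$B_J\{h,\delta\}$. If $I\subset J$, each of these extensions, say of type $s$ and
with $p$ of rank $\mu$, gives a functional $(x,j)\mapsto s(x)+j\mu$ on
$G_I\oplus\Z$. We denote it by $(s,\mu)$ and call it a \emph{test functional}
for $I$. Let $Q_I$ be the set of $(x,j)$ at which all test functionals for $I$
are nonnegative and for which
\begin{equation}\label{exact}
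x+jm_0\in M_{I+Z}\quad\text{modulo }I+Z.
\end{equation}
This monoid is finitely generated by (F1). It contains $N_I$; to see
\eqref{exact}, pass to $B_{I+Z}\{h,\delta\}$, which has the same ordered
$K_0$-group as $B_{I+Z}$. For $I\subset J$, the quotient map sends $N_I$ into
$N_J$ and $Q_I$ into $Q_J$. The test functionals coming from $I+Z$ have the form
$s(x+jm_0)$. So by (F3), \emph{if all test functionals for $I$ are nonnegative
at $(x,j)$, then a positive multiple of $(x,j)$ lies in $Q_I$.}

The part of $Q_I$ of degree zero lies in the saturation of $M_I$, so it is a
finitely generated $M_I$-module. By \eqref{exact}, $\theta_I$ is positive on it
modulo $Z$. Hence there is an integer $c\geq1$ such that, for all $I$,
\begin{equation}\label{conductor}
\theta_I(x)+cz\geq0\quad\text{in }G/I\qquad\text{whenever }(x,0)\in Q_I.
\end{equation}
Let
$$S_I=\{(x,j)\in N_I:0<|j|<c\}\cup\{(x,j)\in Q_I:|j|\geq c\}.$$
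By (F2) and (F4), each homogeneous part of $S_I$ is a finitely generated
$M_I$-module. The nonnegative and nonpositive parts of $Q_I$ are finitely
generated monoids. So an element of $Q_I$ with $|j|\geq c$ is a sum of elements
whose degrees have the same sign and lie, in absolute value, between $c$ and a
fixed bound. Consequently there is a finite set $S_I^0\subset S_I$ such that each
element of $S_I$ is the sum of an element of $M_I$ and of elements of $S_I^0$
whose degrees all have the same sign.

\smallskip
\emph{Step 4: the class of the new projection.}
We claim that there is $m\in m_0+Z$ such that
\begin{equation}\label{key}
\theta_I(x)+jm+2|j|z\geq0\quad\text{in }G/I\qquad(I\in\LL,\ (x,j)\in S_I).
\end{equation}
For each $I$ and each $(x,j)\in S_I^0$, form a pair $(a,j)$ in which $a\in G$
lifts $\theta_I(x)+|j|z\in G/I$. Consider a combination of degree zero of these
pairs, and let $J$ be the sum of the ideals $I$ that occur in it. If all terms
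have $|j|<c$, then the elements $(x,j)$ add up, modulo $J$, to an element of
$N_J$ of degree zero, that is, to an element of $M_J$. Otherwise they add up to
an element of $Q_J$ of degree zero, and the terms $|j|z$ contribute at least
$cz$. By \eqref{theta} and \eqref{conductor}, the combination is positive modulo
$J$ in both cases. Also $a+jm_0\geq0$ modulo $I+Z$, by \eqref{exact}.

Only finitely many conditions are involved. So, after adding to each $a$ a large
multiple of a positive generator of its ideal $I$, we have a consistent system
over $G$ which is solved by $m_0$ modulo $Z$. Proposition \ref{solve} gives $m$
satisfying \eqref{key} on the sets $S_I^0$. By additivity, it satisfies
\eqref{key} on the sets $S_I$.

\smallskip
\emph{Step 5: the maps and the monoids.}
If $Z\subset I$, then $K_0(B'_I)=K_0(B_I)$ as ordered groups, and we keep
$\varphi'_I=\varphi_I$ and $M'_I=M_I$. Representations of $B_I$ extend to
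$B'_I$ with the same type, so the new triple is rich by our choice of $\delta$.

Suppose now that $Z\not\subset I$. The algebra $D_I$ is stably finite by (R1),
so the positive cone of $K_0(D_I)$ is proper. By Proposition \ref{kzero}(ii),
$K_0(D_I)$ therefore embeds in $K_0(B_I')$. The representations $\pi_P^\pm$
agree on $D_I$ but give $p$ different ranks, so
$$K_0(B'_I)=K_0(B_I)\oplus\Z^{\XX_I}\oplus\Z[p].$$
Let $L_I=G_I\oplus\Z\oplus\Z^{\XX_I}$, and define
$\alpha_I:K_0(B_I')\to L_I$ and $\psi_I:L_I\to G/I$ by
\begin{align*}
\alpha_I\bigl(a+(n_P)_P+j[p]\bigr)&=\bigl(\varphi_I(a),\ j,\ (n_P+jr_P)_P\bigr),\\
\psi_I(x,j,w)&=\theta_I(x)+jm+\textstyle\sum_{P\in\XX_I}w_Pq_P.
\end{align*}
Let $\tilde M_I\subset L_I$ be the monoid generated by the elements
$$(x,0,0),\ x\in M_I;\qquad(0,0,e_P),\ P\in\XX_I;\qquad
\bigl(x,j,3|j|\textstyle\sum_Pe_P\bigr),\ (x,j)\in S_I,$$
where the $e_P$ are the standard basis vectors. It is finitely generated by Step
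3, and it generates $L_I$ as a group since $(0,1)\in S_I$. If a positive class
has image $(x,j,w)$ under $\alpha_I$, then $(x,j)\in N_I$, and its ranks
$w_P\pm3j$ under $\pi_P^\pm$ are nonnegative. So $\alpha_I$ carries
$K_0(B'_I)^+$ into $\tilde M_I$.

By \eqref{key}, $\psi_I$ takes generators of the third kind to elements
$\geq z$. Together with \eqref{theta} and $q_P\notin I$, this shows that $\psi_I$
takes nonzero elements of $\tilde M_I$ to nonzero positive elements. Put
$\varphi'_I=\psi_I\alpha_I$ and $M'_I=\psi_I(\tilde M_I)$.

For all $I$, including those containing $Z$, we now have
$$\varphi'_I\bigl(a+(n_P)_P+j[p]\bigr)=
\theta_I\varphi_I(a)+jm+\textstyle\sum_{P\in\XX_I}(n_P+jr_P)q_P.$$
So the $\varphi_I'$ commute with the quotient maps, and
$\varphi'\sigma_*=\varphi$ by the definition of $\theta_0$. If $I\subset J$, then
$M'_I$ maps into $M'_J$. For $Z\not\subset J$ this is because $S_I$ maps into
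$S_J$, and for $Z\subset J$ it follows from \eqref{exact}. This proves (M1).

For (M3), the images of the three kinds of generators generate, together with
$I$, the ideals
$$I+\gen x,\qquad I+U_P,\qquad (I+Z)+\gen{x+jm_0}.$$
All of these belong to $\LL$, the last by \eqref{exact}.

\smallskip
\emph{Step 6: richness.}
By Lemma \ref{push}, it remains to show that $(B'_I,\alpha_I,\tilde M_I)$ is rich
when $Z\not\subset I$. Write $(s,\nu,t)$ for the functional
$s(x)+j\nu+\sum t_Pw_P$ on $L_I$. Suppose that a representation of $B_I'$
restricts on $D_I$ to the sum of a representation of $B_I$ of type $s$ and of
$t_P$ copies of each $H_P$. Then it has type $(s,\rank p-\sum t_Pr_P,t)$. So
(R1) holds by our choice of $\delta$.

The functionals $(0,\pm3,e_P)$ are the types of the $\pi_P^\pm$, and $(s,\mu,0)$
is a type for each test functional $(s,\mu)$. To prove (R2), we show that every
state $(s,\nu,t)$ of $\tilde M_I$ is a nonnegative rational combination of
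these. Certainly $s$ is a state of $M_I$ and $t_P\geq0$. Put $\tau=\sum t_P$. If
all test functionals are nonnegative at $(x,j)$, then
$$s(x)+j\nu+3|j|\tau\geq0.$$
For $j\neq0$ this holds because a positive multiple of $(x,j)$ lies in $S_I$,
and for $j=0$ because $x$ lies in the saturation of $M_I$. Hence the segment
$\{s\}\times[\nu-3\tau,\nu+3\tau]$ cannot be strictly separated from the rational
polyhedral cone spanned by the test functionals. It therefore meets that cone in
a rational point $(s,\mu)$. Since $|\nu-\mu|\leq3\tau$, the remainder
$(0,\nu-\mu,t)$ is a nonnegative rational combination of the $(0,\pm3,e_P)$.
\end{proof}

\section{Examples with simple groups.}

For simple groups the divisibility hypothesis can be dropped. The observation
that makes this possible goes back to \cite{agpt}.

\begin{proposition}\label{simple}
A nonzero ordered group with order unit $(G,u)$ is isomorphic to
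$(K_0(\A),[1])$ for a simple, separable, unital $C^*$-algebra $\A$ of real rank
zero and stable rank one if and only if $G$ is a countable simple Riesz group.
\end{proposition}

\begin{proof}
Only sufficiency needs proof. If $G^+\setminus\{0\}$ has a minimal element, then
$G\cong\Z$ by Riesz decomposition, and a matrix algebra will do. Otherwise each
$g>0$ is a sum of two nonzero positive elements. These have a common lower bound
$w>0$ by Lemma \ref{riesz}(ii). Repeating this, we find $w>0$ with $4w\leq g$.
By Lemma \ref{riesz}(iii), $g-4w=2a+r$ with $a\geq0$ and $0\leq r\leq2w$. So
$g=2(a+2w-r)+3r$, and Theorem \ref{main} applies. The resulting algebra is
simple because $G$ is.
\end{proof}

\begin{example}
Ortus, Pardo and Perera \cite{opp} construct simple Riesz groups $G$, whose
underlying group is a subgroup of $\mathbb Q$, with a hereditary, upward directed
set $D\subsetneq G^+$ such that the $n$-fold sum $D+\dots+D$ equals $G^+$ for
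some $n\ge2$. Realize such a $G$ by a simple algebra $\A$ as in Proposition
\ref{simple}. Using cancellation, lift an increasing cofinal sequence in $D$ to
an increasing sequence of projections in $\A\otimes\mathcal K$. The hereditary
subalgebra they generate is simple, of real rank zero and stable rank one, and
its $K_0$-group has rank one. Its dimension range is $D$, so it is not stable,
although the $n\times n$ matrices over it have dimension range $G^+$.
\end{example}

Recall that a commutative monoid is \emph{conical} if $x+y=0$ implies $x=0$, and
\emph{simple} if each nonzero element is an order unit. It is \emph{separative}
if $x+z=y+z$ implies $x=y$ whenever $z\leq nx$ and $z\leq ny$ for some $n$.

\begin{proposition}
Every nonzero countable, simple, separative, conical refinement monoid $M$ is
isomorphic to $V(\A)$ for a simple separable $C^*$-algebra $\A$ of real rank
zero.
\end{proposition}

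\begin{proof}
If $M$ is cancellative, use Proposition \ref{simple}. Otherwise, since
$M\setminus\{0\}$ is cancellative, we have $z+y=z$ for some nonzero $y$ and $z$.
Then $y$ is a neutral element of $M\setminus\{0\}$. Every element is bounded by
a multiple $ny=y$, so $M\setminus\{0\}$ is a group. By \cite{szy}, this group is
$K_0(\oa)$ for a purely infinite simple algebra $\oa$, with $A$ the edge matrix
of a graph. Then $V(\oa)=\{0\}\sqcup K_0(\oa)\cong M$.
\end{proof}

\begin{remark}
Two questions are left open. The first is whether a countable Riesz group that
is not weakly divisible can always be realized; the algebra would then have
elementary subquotients. Weak divisibility enters our argument in Proposition
\ref{solve} and in \eqref{small}, where it makes room for finite-dimensional
representations of uncontrolled size. The second is whether the algebra in
Theorem \ref{main} can be chosen nuclear. Our building blocks are full free
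products, and the construction gives no information on this point.
\end{remark}

\end{document}
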